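\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\newcommand{\irr}{\operatorname{irr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\step}[2]{\smallskip\emph{Step~#1}~[#2].}

\begin{document}

\title[Irrationality of split abelian varieties]{On the degree of irrationality of split abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
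Let $A$ be a product of $n$ pairwise non-isogenous complex elliptic curves, and let $X\to A$ be an isogeny of prime degree $q$ which is connected over each factor. We prove that the degree of irrationality of $X$ is at least $q\left(n-O(\sqrt{qn}\log n)\right)$. This gives explicit $n$-dimensional abelian varieties over $\overline{\QQ}$ whose degree of irrationality is at least a constant times $(n/\log n)^2$. We also show that the latter bound holds for every map $A\dashrightarrow\PP^n$ with primitive monodromy. The proofs combine a Noether--Fano inequality, a Cayley--Bacharach property of the generic fiber, and traces of holomorphic forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible complex projective variety of dimension $n$. Its \emph{degree of irrationality} $\irr(X)$, introduced by Moh and Heinzer \cite{MH}, is the least degree of a dominant rational map $X\dashrightarrow\PP^n$. We refer to \cite{BDELU,CM} for an overview of this invariant. When $X$ is an abelian variety, a theorem of Alzati and Pirola \cite{AP} gives
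\begin{equation}\label{eq:AP}
\irr(X)\geq n+1,
\end{equation}
and a basic problem is to decide how far this is from the truth.

Abelian surfaces are now understood: their degree of irrationality is $3$ or $4$, and the two cases are classified in \cite{HJY} (see also \cite{Lee} for products of two elliptic curves). In higher dimension, the work of Voisin \cite{V} and Martin \cite{Ma} on zero-cycles led to the bound $\irr(X)\geq (3n+1)/2$ of Colombo, Martin, Naranjo and Pirola \cite{CMNP}, for $X$ very general and $n\geq 3$. These arguments vary $X$ in moduli, so they say nothing about a given abelian variety, such as one defined over a number field. Moreover, the lower bounds we have found in the literature are at most linear in $n$, whereas the obvious map from a product of $n$ elliptic curves to $(\PP^1)^n$ has degree $2^n$.

\smallskip
We show that \eqref{eq:AP} has the wrong order of magnitude already for abelian varieties that differ from a product of elliptic curves by an isogeny of small degree. No assumption of generality is needed.

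\begin{theorem}\label{thm:main}
Let $E_1,\ldots,E_n$ be pairwise non-isogenous complex elliptic curves, with $n\geq 2$. Let $\pi\colon X\to E_1\times\dots\times E_n$ be an isogeny of prime degree $q$ such that the preimage of each factor $E_j$ is connected. Then
\[
\irr(X)\geq q\left(n-1000\sqrt{qn}\,\log_2 n\right).
\]
\end{theorem}

Thus, for fixed $q$ and large $n$, the isogeny multiplies the bound \eqref{eq:AP} by almost $q$. Such an isogeny is obtained by choosing a line bundle of order $q$ on each $E_j$ and taking the cyclic cover defined by their exterior product. Letting $q$ grow with $n$ we get a nearly quadratic bound.

\begin{corollary}\label{cor:main}
Every product of $n\geq2$ pairwise non-isogenous elliptic curves is the target of an isogeny of degree at most $n$ from an abelian variety $X$ with
\[
\irr(X)\geq \left(\frac{n}{4000\log_2 n}\right)^2 .
\]
In particular, no linear function of the dimension bounds the degree of irrationality of abelian varieties defined over $\overline{\QQ}$, or even of those with complex multiplication.
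\end{corollary}

For the product itself we obtain the same order of growth under an assumption on the map. Recall that a generically finite dominant map has \emph{primitive monodromy} if the corresponding extension of function fields has no intermediate field. This is the case when its degree is prime, or when its monodromy is the full symmetric group.

\begin{theorem}\label{thm:primitive}
Let $A$ be a product of $n\geq 2$ pairwise non-isogenous elliptic curves. If $f\colon A\dashrightarrow\PP^n$ is dominant with primitive monodromy, then
\[
\deg f\geq \left(\frac{n}{2000\log_2 n}\right)^2 .
\]
\end{theorem}

We are not able to remove the assumption of primitivity, nor to prove a superlinear bound for all abelian varieties. The constants have not been optimized, and the statements are of interest only for large $n$.

\smallskip
A standard way to study a map to $\PP^n$ is to show that its fibers satisfy a Cayley--Bacharach condition, and to deduce that they are in special position, with the help of the transitivity of monodromy. This technique was developed by Lopez and Pirola \cite{LP} and by Bastianelli \cite{B} (see also \cite{BDELU}). There the condition refers to the canonical system, which on an abelian variety carries no information. We obtain it from the ramification of the map instead. A Noether--Fano inequality shows that the preimage of a line has large genus compared with its degree over most of the $E_j$. It follows that polynomials of rather high degree in a few of the Weierstrass coordinates cannot separate a fiber. If the map has small degree, the fibers then lie on curves of much smaller degree. The family of these curves is a variety of dimension $n+1$ dominating most of the factors, and we reach a contradiction by applying Mumford's trace \cite{Mu} to it rather than to $X$.

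\smallskip
Section \ref{sec:prelim} collects what we need on traces, endomorphisms and multiplier ideals. Section \ref{sec:special} constructs the curves of small degree, and Section \ref{sec:NF} proves the Noether--Fano inequality. The results above are deduced in Section \ref{sec:irr}.

\begin{notation}
Varieties are complex, except in Section \ref{sec:special} and where a ground field $K$ is indicated. We fix pairwise non-isogenous elliptic curves $E_j=\CC/\Lambda_j$, and for $T\subset\{1,\ldots,n\}$ we set $A_T:=\prod_{j\in T}E_j$. The full product is $A$. The map $\pi\colon X\to A$ is either an isogeny as in Theorem \ref{thm:main} or the identity, in which case we put $q=1$. Thus $X=\CC^n/\ker\chi$, where $\chi\colon\bigoplus\Lambda_j\to\mathbb{Z}/q$ is surjective on every $\Lambda_j$.

For $T\neq\emptyset$, the abelian subvariety $X_T:=\pi^{-1}(A_T)$ is of the same kind as $X$. We write $z_j\colon X\to E_j$ for the projection. The symbol $\theta_j$ denotes the numerical class of a point of $E_j$, as well as any of its pull-backs.
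\end{notation}

\section{Preliminaries}\label{sec:prelim}

\subsection{Traces of holomorphic forms}

The next statement is a case of the theorem of Alzati and Pirola \cite{AP}. We recall the argument.

\begin{lemma}\label{lem:AP}
Let $W\dashrightarrow\PP^N$ be a generically finite dominant map of degree $e$. If $W$ dominates a product of $k$ elliptic curves, then $e\geq k+1$.
\end{lemma}

\begin{proof}
Suppose that $k\geq e$. A smooth projective model of $W$ then carries holomorphic $1$-forms $\omega_1,\ldots,\omega_e$ with non-zero wedge product. Near a general point of $\PP^N$, let $\omega_j^{(i)}$ be the pull-back of $\omega_j$ by the $i$-th local inverse, and put $\omega_I^{(i)}=\bigwedge_{j\in I}\omega_j^{(i)}$. Traces of holomorphic forms are holomorphic on $\PP^N$, so $\sum_{i\geq2}\omega_I^{(i)}=-\omega_I^{(1)}$ for every $I\neq\emptyset$. M\"obius inversion over the partitions of $\{1,\ldots,e\}$ gives
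\[
\sum_{\tau}\omega_1^{(\tau(1))}\wedge\dots\wedge\omega_e^{(\tau(e))}=(-1)^e\,e!\;\omega_1^{(1)}\wedge\dots\wedge\omega_e^{(1)},
\]
where $\tau$ runs over the injections $\{1,\ldots,e\}\to\{2,\ldots,e\}$. There is no such injection, a contradiction.
\end{proof}

\subsection{Endomorphisms}

Since the $E_j$ are pairwise non-isogenous, every line bundle on $A$ is an exterior product, and the $\theta_j$ form a basis of $\mathrm{NS}(X)_\QQ$. Likewise, every endomorphism $\varphi$ of $X$ acts on $\CC^n$ by a diagonal matrix, whose entries we denote by $\varphi_j$.

\begin{lemma}\label{lem:end}
Let $a$ be an integer and let $I$ be a non-empty proper subset of $\{1,\ldots,n\}$. If $X$ has an endomorphism with $\varphi_j=a$ for $j\in I$ and $\varphi_j=0$ for $j\notin I$, then $q$ divides $a$. Consequently, if $n\geq 2$, then $q$ divides $\theta_j\cdot W$ for every irreducible curve $W\subset X$ and every $j$.
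\end{lemma}

\begin{proof}
Take $i\in I$, $j\notin I$ and $\lambda_i\in\Lambda_i$, $\lambda_j\in\Lambda_j$ with $\chi(\lambda_i)=1=-\chi(\lambda_j)$. As $\varphi$ preserves $\ker\chi$, we have $a\lambda_i=\varphi(\lambda_i+\lambda_j)\in\ker\chi$. Hence $q$ divides $a$.

If $W\to E_j$ has degree $a>0$, summing its fibers gives a morphism $E_j\to X$. Up to a translation, the composition $X\to E_j\to X$ is an endomorphism as above with $I=\{j\}$.
\end{proof}

\begin{lemma}\label{lem:quotient}
Let $L_0\subset\CC(X)$ be a subfield of finite index $\nu$ containing $\CC(E_j)$ for some $j$. Then either $q$ divides $\nu$, or $L_0=\CC(X/G)$ for a finite subgroup $G\subset X$.
\end{lemma}

\begin{proof}
Let $X\dashrightarrow X_0$ be the map defined by $L_0$, and let $\{x_1,\ldots,x_\nu\}$ be its fiber through a general point $x$. The rational map $\sigma(x)=x_1+\dots+x_\nu$ factors through $X_0$, and it has the form $\sigma(x)=\varphi(x)+c$ for an endomorphism $\varphi$. Since $z_j$ is constant on the fiber, $\varphi_j=\nu$. Summing the equalities $\varphi(x_i)=\varphi(x)$ we find $\varphi^2=\nu\varphi$, so every entry of $\varphi$ is $0$ or $\nu$.

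If some entry is $0$, Lemma \ref{lem:end} applies. Otherwise multiplication by $\nu$ factors through $X_0$. Then $L_0$ is the fixed field of a subgroup of $X[\nu]$, by Galois theory.
\end{proof}

\subsection{Singularities of divisors}

Let $\cJ(D)$ be the multiplier ideal of an effective $\QQ$-divisor $D$ on a smooth projective variety $V$. We use three standard results (see \cite[Sections 9.4 and 9.5]{La}).
\begin{itemize}
\item[(a)] If $\cL$ is a line bundle and $\cL-D$ is ample, then $\omega_V\otimes\cL\otimes\cJ(D)$ has no higher cohomology.
\item[(b)] If $F\subset V$ is a smooth subvariety not contained in the support of $D$, then $\cJ(D|_F)\subset\cJ(D)\cdot\cO_F$. This statement is local, and it also holds for multiplier ideals of ideal sheaves.
\item[(c)] $\cJ(2D)\subset\cJ(D)^2$.
\end{itemize}
The following lemma adapts the argument of Ein and Lazarsfeld \cite{EL1} for pluri-theta divisors (cf.\ also \cite{DH}).

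\begin{lemma}\label{lem:lct}
Let $n\geq 1$ and let $D\equiv\sum t_j\theta_j$ be an effective $\QQ$-divisor on $X$.
\begin{itemize}
\item[(i)] If $t_j<1$ for all $j$, then $\cJ(D)$ has finite colength, at most $q-1$.
\item[(ii)] If $t_j<1/2$ for all $j$ and $n\geq q$, then $\cJ(D)=\cO_X$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove (i) by induction on $n$. Suppose that the zero locus of $\cJ(D)$ contains an irreducible curve $W$, so that $n\geq2$. Choose $j$ with $\theta_j\cdot W>0$. By Lemma \ref{lem:end}, a general fiber $F$ of $z_j$ meets $W$ in at least $q$ points, and $\cJ(D|_F)$ vanishes at all of them by (b). But $F$ is a translate of $X_T$, with $T$ the complement of $j$, and this contradicts the inductive hypothesis. So $\cJ(D)$ has finite colength $c$.

Let $\Theta$ be a line bundle of class $\sum\theta_j$, which has $q$ independent sections. By (a), for every $P\in\Pic^0(X)$ the sheaf $\Theta\otimes\cJ(D)\otimes P$ has no higher cohomology and has $q-c$ independent sections. If $c=q$, the Fourier--Mukai transform of the non-zero sheaf $\Theta\otimes\cJ(D)$ vanishes. This is impossible because that transform is an equivalence \cite{Muk}. Hence $c\leq q-1$.

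For (ii), if $\cJ(D)\subset\mathfrak{m}_x$ for some point $x$, then $\cJ(2D)\subset\mathfrak{m}_x^2$ by (c). The latter ideal has colength $n+1>q$, against (i).
\end{proof}

\section{Points in special position}\label{sec:special}

In this section $K$ is a field of characteristic zero and $Z\subset\PP^N_K$ is a closed point of degree $d$, with $N\geq2$. The Galois group permutes the $d$ geometric points of $Z$ transitively. Hence, if they fail to impose independent conditions on forms of some degree, they satisfy the Cayley--Bacharach condition in that degree. We show that $Z$ then lies on a curve of small degree. The result is a variant of a theorem of Bigatti, Geramita and Migliore \cite{BGM}, and we follow their method.

We need two special cases of the theorems of Macaulay and Gotzmann \cite[Theorems 4.2.10 and 4.3.3]{BH}. Let $(a_i)$ be the Hilbert function of a quotient of a polynomial ring by a homogeneous ideal. If $a_i\leq i$, then $a_{i+1}\leq a_i$. If $a_{i+1}=a_i\leq i$ and the ideal is generated in degree $i$, then $a_t=a_i$ for all $t\geq i$.

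\begin{theorem}\label{thm:curve}
Let $u$ be a positive integer with $d<u^2$, and suppose that $Z$ does not impose independent conditions on forms of degree $4u$. Then there is a unique integral $K$-curve $\Gamma\subset\PP^N_K$ of degree at most $d/u$ containing $Z$. Moreover, $Z$ is a regular point of $\Gamma$, and every cubic form vanishing on $Z$ vanishes on $\Gamma$.
\end{theorem}

\begin{proof}
We work over $\overline K$. Let $R$ be the homogeneous coordinate ring of $\PP^N$, let $I\subset R$ be the ideal of $Z$, and let $h$ be the Hilbert function of $R/I$. The differences $a_i=h(i)-h(i-1)$ form the Hilbert function of $R/(I,l)$, for a general linear form $l$. They add up to $d$, and they are positive for $0\leq i\leq 4u$ because $h(4u)<d$.

Some $i\in[u,2u]$ has $a_i\leq d/u<u$, and from there on the sequence is non-increasing by Macaulay's theorem. It cannot decrease strictly throughout $[3u,4u]$. So we can fix $i\geq 3u$ with
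\[
1\leq a_i=a_{i+1}\leq d/u .
\]
Let $V$ be the scheme defined by $I_i$. By the theorems of Macaulay and Gotzmann, a general hyperplane cuts $V$ in a finite scheme of length $a_i$. Thus $V$ has dimension one, and the union $\Gamma'$ of its one-dimensional components is a reduced curve of degree $e\leq d/u$, defined over $K$.

We claim that $\Gamma'$ meets $Z$. If not, a general projection to $\PP^2$ maps $\Gamma'$ onto a curve of degree $e$ missing the image of $Z$. Its equation is a form $F$ that vanishes on $\Gamma'$ and at no point of $Z$. We have $I_i\subset I(\Gamma')_i$, and multiplication by $F$ embeds $(R/I)_{i-e}$ into $I(\Gamma')_i/I_i$. Comparing the Hilbert function of $\Gamma'$ with that of its plane image, we get
\[
h(i)-h(i-e)\;\geq\; h_{\Gamma'}(i)\;\geq\;\binom{i+2}{2}-\binom{i-e+2}{2}\;>\;2ue,
\]
because $i-e\geq 2u$. But the left side is $a_{i-e+1}+\dots+a_i<ue$, and the claim follows.

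As $Z$ is a single Galois orbit, it lies on a $K$-irreducible component $\Gamma$ of $\Gamma'$. The assertion on cubics holds because $\Gamma\subset V$ and $i\geq3$. Finally, $(d/u)^2<d$. So two distinct integral $K$-curves of degree at most $d/u$ have fewer than $d$ geometric points in common, and each has fewer than $d$ singular geometric points. This gives uniqueness and regularity.
\end{proof}

The hypothesis of Theorem \ref{thm:curve} will be checked by the following well-known consequence of the Riemann--Roch theorem.

\begin{lemma}\label{lem:RR}
Let $\phi\colon C\to\PP^1$ be a map of degree $d$ from a smooth complex projective curve of genus $g$, and let $b=2g-2+2d$ be the degree of its ramification divisor. If $D$ is a divisor such that $H^0(C,\cO(D))$ spans $\CC(C)$ over $\CC(\PP^1)$, then $\deg D\geq b/2$.
\end{lemma}

\begin{proof}
The bundle $\phi_*\cO(D)$ is generically generated by its sections. Hence its degree, which equals $\deg D+1-g-d$, is non-negative.
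\end{proof}

\section{A Noether--Fano inequality}\label{sec:NF}

Let $f\colon X\dashrightarrow\PP^n$ be a dominant map of degree $d$, with $n\geq2$. Let $\ell\subset\PP^n$ be a general line and let $C$ be the normalization of its strict transform in $X$, which is irreducible by Bertini's theorem. We set
\[
b:=2g(C)-2+2d\qquad\text{and}\qquad\delta_j:=\theta_j\cdot C .
\]
Since divisors on $X$ have mild singularities, the base locus of $f$ must contribute heavily to the genus of $C$. An estimate of this kind for pencils on surfaces appears in \cite{EL2}, and arguments treating one factor at a time are used by Pukhlikov \cite{P} for products of Fano varieties.

\begin{theorem}\label{thm:NF}
Suppose that $n>q$. Then there is a set $S$ of $q$ indices such that
\[
\sum_{j\notin S}\delta_j\leq 4b .
\]
\end{theorem}

\begin{proof}
The map $f$ is given by a linear system without fixed divisors in a line bundle $M$, which is big and hence ample. Let $\fa_0$ be the $q$-th power of its base ideal. The numbers $m_j:=M\cdot X_{\{j\}}$ are positive integers, and $qM\equiv\sum m_j\theta_j$. We order the factors so that $m_1\leq\dots\leq m_n$, and we prove the statement for $S=\{1,\ldots,q\}$.

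\step{1}{A tower of ideals} Put $N=n-q+1$, $S_1=S$, and $S_i=\{q+i-1\}$ for $2\leq i\leq N$. Consider the tower
\[
X=Y_0\xrightarrow{\,p_1\,}Y_1\xrightarrow{\,p_2\,}\cdots\xrightarrow{\,p_N\,}Y_N=\{\mathrm{pt}\},\qquad Y_i=A_{\{q+i,\ldots,n\}}\quad(i\geq1).
\]
The fibers of $p_1$ are translates of $X_S$, and those of the other $p_i$ are elliptic curves. Set $D_i=\sum_{j\in S_i}m_j\theta_j$ and $\mu_i=m_{q+i-1}$, the largest coefficient of $D_i$. Let $M_i$ be the class $D_{i+1}+\dots+D_N$ on $Y_i$.

If $\cL$ is a line bundle of class $M_{i-1}$ on $Y_{i-1}$, then $p_{i*}\cL$ is a direct sum of line bundles of class $M_i$, and its formation commutes with base change. For $i\geq2$ this holds because $\cL$ is an exterior product. For $i=1$, the bundle $\cL$ is the pull-back of an exterior product on $A$, and $\pi_*\cO_X$ is a direct sum of elements of $\Pic^0(A)$.

We define ideals $\fa_i\subset\cO_{Y_i}$ inductively, each generated by finitely many sections of line bundles of class $M_i$. The ideal $\fa_0$ is of this form. Each generator $\sigma\in H^0(\cL)$ of $\fa_{i-1}$ is also a section of $p_{i*}\cL$, and we let $\fa_i$ be generated by the components of all these sections. Then $\fa_{i-1}\subset\fa_i\cdot\cO_{Y_{i-1}}$. It follows by induction that no $\fa_i$ vanishes along a divisor.

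\step{2}{An inequality at each level} Starting from $B_N=Y_N$, we construct smooth projective birational models $B_i\to Y_i$ on which $\fa_i$ becomes an invertible ideal $\cO(-Z_i)$. We omit pull-backs from the notation. The class $H_i:=M_i-Z_i$ is nef, since it is represented by effective divisors with no common point.

Suppose that $B_i$ is given. The variety $V:=Y_{i-1}\times_{Y_i}B_i$ is smooth, $K_V\equiv K_{B_i}$, and
\[
\fa_{i-1}\cdot\cO_V=\fc\cdot\cO_V(-Z_i)
\]
for an ideal $\fc$. Let $\beta\in B_i$ and let $\zeta$ be a local equation of $Z_i$ at $\beta$. By the definition of $\fa_i$, some generator $\sigma$ of $\fa_{i-1}$ has a component equal to $\zeta$ times a unit. Then $\sigma/\zeta$ lies in $\fc$, and it cuts on the fiber over $\beta$ a divisor of class $D_i$. Apply Lemma \ref{lem:lct}(ii) to this fiber (with $n=q=1$ when $i\geq2$), and then property (b). We find that $\cJ(\fc^t)=\cO_V$ for $0<t<1/(2\mu_i)$. In other words,
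\[
\ord_E(\fc)\leq 2\mu_i(a_E+1)
\]
for every prime divisor $E$ over $V$, where $a_E$ is its discrepancy.

The ideal $\fc$ vanishes on no fiber of $V\to B_i$. Nor does it vanish on a divisor dominating $B_i$, since $\fa_{i-1}$ has no divisorial zeros. So its zero locus has codimension at least two. Therefore $\ord_E(\fc)>0$ implies $a_E\geq1$, and $\ord_E(\fc)\leq4\mu_ia_E$ for all $E$.

Let $B_{i-1}\to V$ be a log resolution of $\fc$, and write $\fc\cdot\cO_{B_{i-1}}=\cO(-F_i)$. Then $Z_{i-1}=F_i+Z_i$, and we have shown that
\begin{equation}\label{eq:level}
4\mu_iK_{B_{i-1}/V}-F_i\ \text{ is effective},\qquad F_i\equiv D_i+H_i-H_{i-1}.
\end{equation}

\step{3}{Summation} The map $f$ is a morphism on $B_0$, and $H_0$ is $q$ times the pull-back of a hyperplane. We identify $C$ with the preimage of $\ell$ in $B_0$. It meets every effective divisor non-negatively. Put $\kappa_i=K_{B_i}\cdot C$ and $h_i=H_i\cdot C\geq0$, so that $h_0=qd$ and $\kappa_N=h_N=0$. By \eqref{eq:level},
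\[
4(\kappa_{i-1}-\kappa_i)\geq\frac{D_i\cdot C+h_i-h_{i-1}}{\mu_i}.
\]
As $1\leq\mu_1\leq\dots\leq\mu_N$, adding these inequalities gives
\[
4\kappa_0\;\geq\;\sum_{j>q}\delta_j-\frac{h_0}{\mu_1}+\sum_{i=1}^{N-1}h_i\left(\frac1{\mu_i}-\frac1{\mu_{i+1}}\right)\;\geq\;\sum_{j>q}\delta_j-qd .
\]
By adjunction $2g(C)-2=\kappa_0+(n-1)d$, that is $b=\kappa_0+(n+1)d$. Hence $\sum_{j>q}\delta_j\leq4\kappa_0+qd\leq4b$.
\end{proof}

\section{Degree of irrationality}\label{sec:irr}

We keep the notation of the previous section, and we regard $K:=\CC(\PP^n)$ as a subfield of $\CC(X)$ by means of $f$. All our results follow from the next theorem. It implies that the general fiber of a map of small degree contains two points with almost all their coordinates in common.

\begin{theorem}\label{thm:structure}
Let $f\colon X\dashrightarrow\PP^n$ be a dominant map of degree $d$, and set $w:=\lceil200\sqrt d\,\log_2d\rceil$. Suppose that $n\geq q+2w$. Then there is a set $J$ of $n-q-w$ indices such that the compositum
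\[
L_J:=K\cdot\CC(A_J)\subset\CC(X)
\]
is not of the form $\CC(X/G)$ for any finite subgroup $G\subset X$. In particular, $L_J\neq\CC(X)$.
\end{theorem}

\begin{proof}
Let $u:=\lfloor\sqrt d\rfloor+1$. By Lemma \ref{lem:AP} we have $d>n>2w$, so $\sqrt d>400$. Hence
\begin{equation}\label{eq:numerics}
d<u^2\qquad\text{and}\qquad 192\,u\log_2d\leq w .
\end{equation}
Take $S$ as in Theorem \ref{thm:NF}. Let $J$ be obtained from the complement of $S$ by removing $w$ indices with the largest values of $\delta_j$. Then $|J|\geq w$ and
\begin{equation}\label{eq:small}
\delta_j<4b/w\qquad\text{for all }j\in J .
\end{equation}
Suppose that $L_J=\CC(X/G)$ for a finite subgroup $G$, and put $d_0:=[L_J:K]=d/|G|$. Note that $d_0>1$ by Lemma \ref{lem:AP}. We derive a contradiction in three steps.

\step{1}{The Cayley--Bacharach condition} Let $x_j,y_j$ be Weierstrass coordinates on $E_j$. Each proper field extension at least doubles the degree. So there is a non-empty set $T_0\subset J$ with $|T_0|\leq\log_2d$ whose coordinates generate $L_J$ over $K$. Call a set $T$ \emph{small} if
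\[
T_0\subset T\subset J\qquad\text{and}\qquad|T|\leq2\log_2d .
\]
For such a set, the elements $(x_j,y_j)_{j\in T}$ of $L_J$ define a closed point
\[
Z_T\in\mathbb{A}^{2|T|}_K\subset\PP^{2|T|}_K
\]
with residue field $L_J$, and thus of degree $d_0$. We claim that $Z_T$ does not impose independent conditions on forms of degree $4u$.

The group $G$ preserves $f$ and acts freely on $X$, so it acts freely on $C$. The curve $C_0:=C/G$ has degree $d_0$ over $\ell$, with ramification divisor of degree $b_0=b/|G|$. For $j\in J$, the map $z_j$ descends to $C_0$ and has degree $\delta_j/|G|$ there.

If the claim failed, $L_J$ would have a $K$-basis made of monomials of degree at most $4u$ in $(x_j,y_j)_{j\in T}$. As $\ell$ is general, they would restrict to a basis of $\CC(C_0)$ over $\CC(\ell)$. These restrictions belong to $H^0(C_0,\cO(D))$, where $D=12u\sum_{j\in T}z_j^*(0)$. By \eqref{eq:numerics} and \eqref{eq:small},
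\[
\deg D<12u\cdot2\log_2d\cdot\frac{4b_0}{w}\leq\frac{b_0}{2},
\]
which contradicts Lemma \ref{lem:RR}.

\step{2}{A single curve for all the factors} By Theorem \ref{thm:curve}, for each small set $T$ the point $Z_T$ lies on a unique integral $K$-curve $\Gamma_T$ of degree at most $d_0/u<\sqrt d$. It is a regular point of $\Gamma_T$. The Weierstrass equations, being cubic, hold on $\Gamma_T$.

If $T\subset T'$ are small, the coordinate projection sends $Z_{T'}$ to $Z_T$. It does not contract $\Gamma_{T'}$ to $Z_T$, since $\Gamma_{T'}$ has fewer than $d_0$ geometric components. So the closure of the image is an integral curve through $Z_T$ of degree at most $d_0/u$, and it equals $\Gamma_T$ by uniqueness. The map $\Gamma_{T'}\dashrightarrow\Gamma_T$ has degree at most $\deg\Gamma_{T'}<\sqrt d$.

Starting from $T=T_0$, add to $T$ an index $j\in J$ whenever the projection $\Gamma_{T\cup\{j\}}\dashrightarrow\Gamma_T$ is not birational. After $k$ additions, $\Gamma_T\dashrightarrow\Gamma_{T_0}$ has degree at least $2^k$, so $k<\frac12\log_2d$. Thus all the sets under consideration have at most $\frac32\log_2d+1$ elements and are small. The process ends with a set $T$ for which $\Gamma_{T\cup\{j\}}\dashrightarrow\Gamma_T$ is birational for every $j\in J$. Write $\Gamma=\Gamma_T$ and $Z=Z_T$.

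\step{3}{The trace} For $j\in J$, the local ring of $\Gamma_{T\cup\{j\}}$ at $Z_{T\cup\{j\}}$ dominates the discrete valuation ring $\cO_{\Gamma,Z}$ and has the same fraction field. Hence the two rings coincide. So there are elements $\tilde x_j,\tilde y_j\in\cO_{\Gamma,Z}$ that satisfy the equation of $E_j$ and have residues $x_j,y_j\in L_J$. The $x_j$ with $j\in J$ are algebraically independent over $\CC$, and therefore so are the $\tilde x_j$.

Let $W$ be a complex variety with function field $K(\Gamma)$. We have just shown that $W$ dominates $A_J$. On the other hand, some affine coordinate $t$ of $\Gamma$ is transcendental over $K$, and
\[
[K(\Gamma):K(t)]\leq\deg\Gamma<\sqrt d .
\]
Since $K(t)\cong\CC(\PP^{n+1})$, Lemma \ref{lem:AP} gives $|J|<\sqrt d$. This contradicts $|J|\geq w$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
Let $f\colon X\dashrightarrow\PP^n$ have degree $d=\irr(X)$, and put $\rho:=\sqrt{qn}\,\log_2n$. We may assume $n>1000\rho$ and $d<qn$, as otherwise there is nothing to prove. Then $q<n$ and $d<n^2$, so that $q\leq\rho$ and $w\leq400\rho+1$. Hence $q+2w\leq803\rho<n$, and Theorem \ref{thm:structure} applies.

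Let $J$ be the set it provides. By Lemma \ref{lem:quotient}, the index $[\CC(X):L_J]$ is a multiple of $q$. By Lemma \ref{lem:AP}, $[L_J:K]\geq|J|+1$. Therefore
\[
d\geq q\,(n-q-w+1)\geq q\,(n-1000\rho),
\]
as required. \qed

\subsection*{Proof of Corollary \ref{cor:main}}
Set $Q:=n/(2000\log_2n)^2$, so that the asserted bound is $Qn/4$. If $Q<2$, it follows from \eqref{eq:AP} with $X=A$. Otherwise Bertrand's postulate gives a prime $q$ with $Q/2\leq q\leq Q$. Choose $\chi\colon\bigoplus\Lambda_j\to\mathbb{Z}/q$ surjective on every $\Lambda_j$, and let $X=\CC^n/\ker\chi$. Then $1000\sqrt{qn}\log_2n\leq n/2$, and Theorem \ref{thm:main} gives $\irr(X)\geq qn/2\geq Qn/4$.

For the last assertion, take curves $E_j$ with complex multiplication by distinct imaginary quadratic fields. \qed

\subsection*{Proof of Theorem \ref{thm:primitive}}
Here $X=A$ and $q=1$. Suppose that $d=\deg f<(n/(2000\log_2n))^2$. Then $n>2000$ and $d<n^2$, so $w\leq n/5+1$ and $n\geq1+2w$. Theorem \ref{thm:structure} yields a non-empty set $J$ with $L_J\neq\CC(A)$, while $L_J\neq K$ by Lemma \ref{lem:AP}. Thus $L_J$ is an intermediate field, and the monodromy of $f$ is not primitive. \qed

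\end{document}
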